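\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{0}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Tab}{\mathrm{Tab}}
\newcommand{\poly}{\mathrm{poly}}

\title{Fault-Tolerant Computation against a Constant Fraction\\ of Adversarial Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Boolean circuit of width $S$ and depth $D$ can be simulated by a circuit of width $\poly(S)$ and depth $O(D\log S)$ that stays correct when an adversary overwrites a constant fraction of its wires after every layer. The simulating circuit has fan-in and fan-out two, and its input and output are written in a code that does not depend on the circuit being simulated. To our knowledge, earlier schemes of polynomial size tolerate only a vanishing fraction of such faults. We also simulate a random-access machine with $S$ bits of memory against the same kind of adversary, using width $O(S\log S)$ and $O(\log S)$ layers per memory access.

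The machine's registers use the set-multilinear encoding from the recent PCP of Amireddy, Behera, Srinivasan, Sudan and Willumsgaard. We show that it supports fault-tolerant computation on short strings. For long strings, we store the set-multilinear form in an expander code on which substitutions of variables act by permuting coordinates. The construction is deterministic and uses no recursion.
\end{abstract}

\tableofcontents

\section{Introduction}

Von Neumann~\cite{vN56} showed that a circuit can be made reliable when its gates fail independently with a small constant probability. For stored data, coding theory offers much more: a constant fraction of the bits may be corrupted, in positions chosen by an adversary. It is natural to ask for the same guarantee for computation.
\begin{quote}
\emph{Can every circuit be simulated, with polynomial overhead, by a circuit that remains correct when an adversary corrupts a constant fraction of the wires in every layer?}
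\end{quote}
This fault model goes back to G\'al and Szegedy~\cite{GS95}. Its quantum version was proposed by Anshu, Breuckmann and Nguyen~\cite{ABN24} as a route to the quantum PCP conjecture. The classical version is the subject of recent work of Anshu, Breuckmann, Golowich, Nguyen and Vazirani~\cite{ABGNV26}. In this paper we answer the classical question affirmatively, with logarithmic overhead in depth.

Let us spell out what is being asked. An adversary can destroy a raw input bit, so inputs and outputs are written in an error-correcting code, as in Spielman's coded model~\cite{Spi96}. The code must be fixed before the circuit, since otherwise it could simply contain the answer. A scheme is measured by its \emph{width}, its \emph{depth}, and the \emph{fraction} of faults that it tolerates per layer. Scratch wires count toward the width. Thus any part of the circuit that occupies a small fraction of a layer can be wiped out entirely.

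\paragraph{The Ingredients in a Fault-Tolerant Circuit:} A scheme has to do three things: (1) store data, (2) move individual logical bits to where they are needed, and (3) multiply them. Expander codes solve the first problem. They have a constant-depth circuit that halves the number of errors~\cite{SS96,Zem01}, and running it repeatedly gives a memory that withstands the adversary~\cite{CV07}.

The difficulty is to keep this protection during (2) and (3). The adversary gets a fresh budget at every layer. If we decode a code in small pieces, and each piece takes more than a constant number of layers, then the adversary has time to visit all the pieces. We therefore arrange for \emph{every} intermediate state to lie in a code with constant relative distance and constant-depth error reduction.

\paragraph{Our results and ideas:} Theorem~\ref{thm:circuit} simulates a circuit of width $S$ and depth $D$ in width $O(S^6\log^3 S)$ and depth $O(D\log S)$. Theorem~\ref{thm:ram} treats sequential computation with data-dependent addressing, and there the width is $O(S\log S)$. Both tolerate a constant fraction of faults per layer for an unlimited number of layers. The second stores its registers in the following encoding.

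\paragraph{The set-multilinear encoding:} Amireddy, Behera, Srinivasan, Sudan and Willumsgaard~\cite{ABSSW26} remove proof composition from the PCP theorem by a change of representation. They write each index of a string of length $m^c$ with $c$ digits in base $m$, and give each digit its own block of $m$ variables. The string becomes the coefficient vector of a set-multilinear form of degree $c$, and the encoding is the evaluation table of this form. (As they note, it refines an encoding from~\cite{DFKRS11}.) Three properties of the table matter to us.
\begin{enumerate}
\item[(P1)] Any entry, and so any coefficient, can be corrected with $2^c$ queries.
\item[(P2)] An invertible linear substitution within a block permutes the entries.
\item[(P3)] The product of two forms on disjoint blocks has as its table the outer product of their tables.
\end{enumerate}
For constant $c$, the first property lets us read and write any bit in a constant number of layers. The table of a string of length $\poly(\log S)$ can be made to have length $S^{o(1)}$, so it serves as the register file of our random-access machine. A Hadamard code would be too long here, for the same reason as in~\cite{ABSSW26}.

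\paragraph{A symmetric encoding:} For a string of length $S$ we take $c=\log S$ blocks of two variables. The table now has polynomial length, but (P1) is useless and the relative distance vanishes. Our main step is to build a code with error reduction and analogues of (P2) and (P3).

Let $G$ be the group of substitutions generated by swapping the two variables of a block and by negating one of them. Instead of evaluating the substituted forms at a point, we apply to them a few linear functionals. We choose these by solving a linear system, so that the result lies in an expander code. A count of equations gives a nonzero solution. Since $G$ acts irreducibly on the forms, a nonzero solution loses no information.

Every linear map on one block is a combination of four elements of $G$, so it can be applied to the codeword in constant depth. This lets us sum out an index one digit at a time, reducing errors between digits. Matrix-vector products and coordinatewise products are both outer products followed by such a digit-by-digit step. At the end, the unwanted factor holds a \emph{known} vector, and it can be discarded in constant depth.

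\paragraph{Comparison with earlier work:} G\'al and Szegedy~\cite{GS95} tolerate a constant fraction of faults for a relaxed version of symmetric functions. They handle general functions when the input comes with a PCP-like certificate that depends on the function. Spielman~\cite{Spi96} handles general computation with polylogarithmic overhead, for random faults. The closest work is~\cite{ABGNV26}, which develops classical adversarial fault tolerance and uses a fault-detecting scheme to obtain PCPs of length $s^{1+\epsilon}$ with inverse-polylogarithmic soundness. As far as we know, no earlier scheme of polynomial size with a circuit-independent encoding, theirs included, tolerates a constant fraction of faults.

Several of our tools are borrowed. The code is a Tanner code~\cite{Tan81} on a zig-zag product~\cite{RVW02}, decoded as in~\cite{SS96,Zem01}. Expander codes with large symmetry groups appear in~\cite{KL12,PK22}. Using code automorphisms and their linear span as logical gates is familiar from quantum fault tolerance~\cite{GR13,M25}, and automorphisms and group algebras are used in short PCPs~\cite{GJ26}. Multiplying by passing to a tensor code is close to Meir's construction~\cite{Mei13}, and summing digit by digit is the pattern of the sum-check protocol~\cite{LFKN92}.

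We have not optimized the constants or the exponent $6$. We do not obtain near-linear width and polylogarithmic depth overhead simultaneously for general circuits, and we prove nothing about quantum circuits.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} defines the model, states the two theorems, and reduces them to constructing sequences of local maps between codewords. Section~\ref{sec:encodings} describes the two encodings. Section~\ref{sec:ops} implements linear maps and products. Sections~\ref{sec:circuit} and~\ref{sec:ram} prove the theorems. The proofs deferred from Section~\ref{sec:prelim} are in Appendix~\ref{app:prelim}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\F$ is the field with three elements, $\one$ is the all-ones vector, and $\dist$ is relative Hamming distance. We write $x\odot x'$ for the coordinatewise product. The tensor product $f\otimes f'$ of two words is the array with entries $f(i)f'(j)$.

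\subsection{Faulty Circuits}

\begin{definition}[Circuits and faulty runs]
A \emph{circuit} of width $W$ and depth $T$ is a sequence of maps $\Gamma_1,\dots,\Gamma_T:\{0,1\}^W\to\{0,1\}^W$ in which every output bit depends on at most two input bits. It is \emph{physical} if, in each layer, every input bit is also read by at most two output bits. A \emph{$\gamma$-faulty run} is any sequence $y_0,\dots,y_T\in\{0,1\}^W$ with
\[
\dist\big(y_t,\Gamma_t(y_{t-1})\big)\le\gamma\qquad\text{for } t=1,\dots,T.
\]
\end{definition}

\begin{definition}[Simulation]
A map $\Enc:\mathcal X\to\{0,1\}^W$ is an \emph{$\eta$-encoding} if it is computable in time $\poly(W)$, and $x$ can be recovered in time $\poly(W)$ from any string within distance $\eta$ of $\Enc(x)$. A physical circuit \emph{$(\gamma,\eta)$-simulates} $C:\mathcal X\to\mathcal X$ if for every $x$ and every $\gamma$-faulty run,
\[
\dist(y_0,\Enc(x))\le\eta\quad\Longrightarrow\quad\dist\big(y_T,\Enc(C(x))\big)\le\eta .
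\]
\end{definition}

The adversary is thus computationally unbounded, knows the input, and may also corrupt the first and last layers.

\begin{framed}
\begin{theorem}[Fault-tolerant circuits]\label{thm:circuit}
There are absolute constants $\gamma,\eta>0$ such that the following holds. For every $S\ge2$ there is an $\eta$-encoding $\Enc:\{0,1\}^S\to\{0,1\}^W$ with $W=O(S^6\log^3S)$, under which every circuit $C$ of width $S$ and depth $D$ is $(\gamma,\eta)$-simulated by a physical circuit of width $W$ and depth $O(D\log S)$.

Furthermore, the physical circuit can be constructed from $C$ in deterministic polynomial time.
\end{theorem}
\end{framed}

\paragraph{Random-access programs.} A machine has a memory $x\in\{0,1\}^S$, where $S=2^r$, and registers $z\in\{0,1\}^w$ with $w\ge r$. The first $r$ registers form an address $\ba$. A \emph{program} is a fixed sequence of instructions of three kinds:
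\[
\text{gate: } z_i\gets\phi(z_j,z_k),\qquad \text{load: } z_i\gets x_{\ba},\qquad \text{store: } x_{\ba}\gets z_i ,
\]
where $\phi$ is any Boolean function of two bits. A step of a standard machine with $O(\log S)$-bit words can be carried out by $\poly(\log S)$ such instructions on $\poly(\log S)$ registers.

\begin{framed}
\begin{theorem}[Fault-tolerant random access]\label{thm:ram}
For every constant $p\ge1$ there are $\gamma,\eta>0$ such that the following holds. For $S=2^r\ge2$ and $r\le w\le r^p$ there is an $\eta$-encoding of the pairs $(x,z)$ of length $W=O(S\log S)$, under which every program with $T_1$ gates and $T_2$ loads and stores is $(\gamma,\eta)$-simulated by a physical circuit of width $W$ and depth $O(T_1+T_2\log S)$.

Furthermore, the physical circuit can be constructed in deterministic time $\poly(S,T_1,T_2)$.
\end{theorem}
\end{framed}

\subsection{Expanders}

A regular multigraph is a \emph{$\lambda$-expander} if its normalized adjacency operator has norm at most $\lambda$ on real functions of mean zero. For a bipartite multigraph with equal sides we use the operator from one side to the other.

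\begin{fact}[Mixing, see~\cite{HLW06}]\label{fact:mixing}
In a $\lambda$-expander, the probability that a random edge goes from a set of density $\alpha$ to a set of density $\beta$ is within $\lambda\sqrt{\alpha\beta}$ of $\alpha\beta$.
\end{fact}

\begin{fact}[Expanders of every size, see~\cite{Gol20,HLW06}]\label{fact:expanders}
For every $\lambda>0$ there is a $\Delta_0$ such that, for every $n$, an undirected $\Delta_0$-regular $\lambda$-expander on $n$ vertices can be constructed in time $\poly(n)$.
\end{fact}

\begin{fact}[Cayley expanders, \cite{AR94,WX08}]\label{fact:cayley}
Fix $\lambda>0$. Given a finite group $G$ with $|G|\ge2$, one can find in deterministic time $\poly(|G|)$ elements $s_1,\dots,s_d$, with $d=O(\log|G|)$, such that the multigraph with edges $g\to gs_j$ is a $\lambda$-expander.
\end{fact}

\subsection{Correctable Codes and Moves}

A map between words over $\F$ is \emph{$\kappa$-local} if every output symbol reads at most $\kappa$ input symbols, and every input symbol is read by at most $\kappa$ output symbols. The map need not be linear, and each output symbol may use its own hard-wired constants.

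\begin{definition}[Correctable code]
A linear code $\cC\subseteq\F^n$ is \emph{$(\kappa,\rho)$-correctable} if there is a $\kappa$-local map $R:\F^n\to\F^n$ such that, for all $f\in\cC$ and $y\in\F^n$,
\[
\dist(y,f)\le\rho\quad\Longrightarrow\quad\dist(R(y),f)\le\tfrac12\dist(y,f).
\]
\end{definition}

We say \emph{local} and \emph{correctable} when the parameters are constants independent of the length. All maps $R$ below are constructed in polynomial time. Taking $y=f$ shows that $R$ fixes every codeword. Taking $y$ to be another codeword then shows that \emph{every nonzero codeword has more than a $\rho$ fraction of nonzero entries}.

\begin{lemma}[Closure properties]\label{lem:closure}
\leavevmode
\begin{enumerate}
\item The repetition code of any length is correctable.
\item The tensor product of two correctable codes is correctable.
\item The direct sum of a constant number of correctable codes, whose lengths are within a constant factor of each other, is correctable.
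\end{enumerate}
\end{lemma}

The next lemma removes the adversary from the picture. It says that we only have to get from each codeword to the next by a local map. We call these maps \emph{moves}. For $f\in\F^n$, let $\langle f\rangle\in\{0,1\}^W$ be the string with two bits for each symbol of $f$, padded with zeros.

\begin{lemma}[From moves to circuits]\label{lem:compile}
For all $\kappa,\rho$ there are $K,\gamma,\eta>0$ such that the following holds. Let $\cC\subseteq\F^n$ be $(\kappa,\rho)$-correctable and let $W=Kn$.
\begin{enumerate}
\item A codeword $f$ can be recovered in polynomial time from any string within distance $\eta$ of $\langle f\rangle$.
\item Given $\kappa$-local maps $\Lambda_1,\dots,\Lambda_T:\F^n\to\F^n$, one can construct in polynomial time a physical circuit of width $W$ and depth $KT$ with the following property. Whenever $f_0,\dots,f_T\in\cC$ satisfy
\[
\dist(\Lambda_t(f_{t-1}),f_t)\le\rho/2\qquad\text{for all } t,
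\]
every $\gamma$-faulty run that starts within distance $\eta$ of $\langle f_0\rangle$ ends within distance $\eta$ of $\langle f_T\rangle$.
\end{enumerate}
\end{lemma}

Both lemmas are routine, and we prove them in Appendix~\ref{app:prelim}.

\section{Two Encodings}\label{sec:encodings}

This section describes two ways of storing a set-multilinear form. The first is its evaluation table, which we use for a constant number of blocks. The second is a symmetric expander code, which we use for a logarithmic number of blocks.

\begin{definition}[Set-multilinear encoding, \cite{ABSSW26}]\label{def:psi}
Index the entries of $z\in\F^{m^c}$ by their base-$m$ digits $\ba=(a_1,\dots,a_c)$, and let
\[
\Psi(z)=\sum_{\ba}z_{\ba}\,Y_{1,a_1}Y_{2,a_2}\cdots Y_{c,a_c}.
\]
We call $Y_{i,0},\dots,Y_{i,m-1}$ the $i$th \emph{block} of variables. We identify $z$ with $\Psi(z)$, and the space of these forms with $(\F^m)^{\otimes c}$. The basis vector $e_{\ba}=e_{a_1}\otimes\dots\otimes e_{a_c}$ is the monomial indexed by $\ba$.
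\end{definition}

\subsection{Encoding Short Strings using Evaluation Tables}

Let $U=(\F^m)^c$. For $u\in U$ and $I\subseteq[c]$, let $u_I$ be $u$ with the blocks outside $I$ set to zero. For all $u,v\in U$,
\begin{equation}\label{eq:correct}
\Psi(z)(u)=\sum_{I\subseteq[c]}(-1)^{c-|I|}\,\Psi(z)(v+u_I).
\end{equation}
Indeed, for a monomial the right side is the expansion of $\prod_i\big((v_{i,a_i}+u_{i,a_i})-v_{i,a_i}\big)$.

A self-corrector would choose $v$ at random. Our circuits are deterministic, so we repeat the table and let each copy use its own $v$. For $M\ge1$ define
\[
\Tab(z):U\times U\times[M]\to\F,\qquad \Tab(z)(u,v,k)=\Psi(z)(u).
\]

\begin{lemma}\label{lem:table}
Fix $c$. For all $m$ and $M$:
\begin{enumerate}
\item For every index $\ba$ there is a $2^c$-local map that sends $\Tab(z)$ to the constant array $z_{\ba}\one$, for every $z$.
\item The code $\{\Tab(z)\}$ is correctable, with parameters that depend only on $c$.
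\end{enumerate}
\end{lemma}

\begin{proof}
Let $u^*=(e_{a_1},\dots,e_{a_c})\in U$, so that $\Psi(z)(u^*)=z_{\ba}$. By~\eqref{eq:correct}, the first item is achieved by the map whose output at $(u,v,k)$ is $\sum_I(-1)^{c-|I|}y(u+u^*_I,v,k)$.

For the second item, call the entries with a given $u$ a \emph{row}. Each row of a table is a repetition codeword. Let $R_0$ and $\rho\le1$ be the corrector and radius for the repetition code from Lemma~\ref{lem:closure}, and choose $j$ with $2^j\ge2^{c+3}/\rho$. Define
\[
\Lambda(y)(u,v,k)=\sum_{I\subseteq[c]}(-1)^{c-|I|}\,y(v+u_I,\,u,\,k).
\]
Each map $(u,v,k)\mapsto(v+u_I,u,k)$ is a bijection, so $\Lambda$ is $2^c$-local. By~\eqref{eq:correct} it fixes every table. The corrector applies $R_0^j$ to every row, then $\Lambda$, and then $R_0^j$ to every row again.

Suppose the error density is $\epsilon\le\rho^2/2^{c+1}$. Call a row \emph{heavy} if its error density exceeds $\rho$. At most an $\epsilon/\rho$ fraction of the rows are heavy. After the first pass, the errors outside heavy rows have total density at most $2^{-j}\epsilon$. Call these errors \emph{residual}.

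An output of $\Lambda$ is wrong only if it reads a heavy row or a residual error. For fixed $u$ and $I$, the map $v\mapsto v+u_I$ is a bijection. So in \emph{every} row, the outputs that read a heavy row have density at most $2^c\epsilon/\rho\le\rho/2$. The outputs that read a residual error have total density at most $2^{c-j}\epsilon$. They therefore exceed density $\rho/2$ in at most a $2^{c+1-j}\epsilon/\rho$ fraction of the rows. In all other rows, the last pass shrinks the error by a factor $2^j$. The final error density is at most
\[
2^{c+1-j}\epsilon/\rho+2^{-j}\big(2^c\epsilon/\rho+2^{c-j}\epsilon\big)\le2^{c+2-j}\epsilon/\rho\le\epsilon/2 .\qedhere
\]
\end{proof}

\subsection{Encoding Long Strings using Symmetric Expander Codes}

We now construct a correctable code on which a given group acts by permutations, and which contains a given representation of that group. If $\Omega=G\times B$ and $h\in G$, we let $h$ act on $y\in\F^\Omega$ by
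\[
(h\cdot y)(g,b)=y(h^{-1}g,b).
\]

\begin{framed}
\begin{theorem}[Symmetric encoding]\label{thm:symmetric}
There are absolute constants $\kappa_0,\rho_0>0$ such that the following holds. Let $G$ be a finite group with $|G|\ge2$. Let $V$ be a representation of $G$ over $\F$ that is a direct sum of pairwise non-isomorphic irreducible representations. Then there are a set $\Omega=G\times B$ with $|B|=O(\log|G|)$, a code $\cT\subseteq\F^\Omega$, and a linear map $E:V\to\cT$ such that:
\begin{enumerate}
\item $\cT$ is $(\kappa_0,\rho_0)$-correctable and contains $\one$.
\item $E$ is injective.
\item $E(hv)=h\cdot E(v)$ for all $h\in G$ and $v\in V$.
\end{enumerate}
Furthermore, given the decomposition of $V$, all of these can be constructed in time $\poly(|G|,\dim V)$.
\end{theorem}
\end{framed}

\paragraph{Proof Overview.} We build a constant-degree expander on which $G$ acts, and let $\cT$ be a Tanner code on it. Linear maps $V\to\cT$ that satisfy the third item are the solutions of a linear system with more unknowns than equations. Irreducibility makes a nonzero solution injective.

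\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Let $\lambda=1/3000$. Take $s_1,\dots,s_d\in G$ from Fact~\ref{fact:cayley}, and a $\Delta_0$-regular $\lambda$-expander $H$ on $[d]$ from Fact~\ref{fact:expanders}.

\paragraph{The graph.} Let $B$ be the set of walks of length two in $H$, with parallel edges distinguished. Put $\Delta=\Delta_0^2$, so that $|B|=d\Delta$. We define a bipartite multigraph with both sides equal to $G\times[d]$ and with edge set $\Omega=G\times B$. If $b$ visits $i,j,k$ in this order, write $s_b=s_j$, and let the edge $(g,b)$ join
\[
\text{the left vertex }(g,i)\qquad\text{to}\qquad\text{the right vertex }(gs_b,k).
\]
The edges at the left vertex $(g,i)$ are the pairs $(g,b)$ with $b$ starting at $i$. The edges at the right vertex $(g,k)$ are the pairs $(gs_b^{-1},b)$ with $b$ ending at $k$. Both degrees are $\Delta$. We order the edges at each vertex by a fixed order on $B$.

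The normalized adjacency operator is $\mathsf{HPH}$. Here $\mathsf H$ averages over a step of $H$ in the second coordinate, and $\mathsf P$ is the permutation operator $(\mathsf P\varphi)(g,j)=\varphi(gs_j,j)$. Let $\mathsf J$ average over the whole second coordinate. Since $\|\mathsf H-\mathsf J\|\le\lambda$, we have $\|\mathsf{HPH}-\mathsf{JPJ}\|\le2\lambda$. The operator $\mathsf{JPJ}$ applies $\mathsf J$ and then the adjacency operator of the Cayley graph, so it has norm at most $\lambda$ on functions of mean zero. Hence our graph is a $10^{-3}$-expander.

\paragraph{The code.} Let $C_0\subseteq\F^\Delta$ be maximal among the linear codes that contain $\one$ and have minimum distance at least $\Delta/20$. By maximality, the balls of radius $\Delta/20$ around its codewords cover $\F^\Delta$. Each ball has at most $3^{\Delta/3}$ points, because the ternary entropy of $1/20$ is less than $0.22$. So $\dim C_0\ge2\Delta/3$.

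Let $\cT$ consist of the words in $\F^\Omega$ whose restriction to the edges at every vertex lies in $C_0$. Then $\one\in\cT$.

\paragraph{Error reduction.} The map $R$ replaces the word at each left vertex by a nearest codeword of $C_0$, and then does the same at each right vertex. It is $\Delta^2$-local. Suppose $\dist(y,f)=\epsilon\le1/3200$ for some $f\in\cT$.

Call a left vertex \emph{bad} if at least $\Delta/40$ of its edges are wrong. The bad left vertices have density $\alpha\le40\epsilon\le1/80$, and after the first pass only their edges can be wrong. Call a right vertex \emph{bad} if at least $\Delta/40$ of its edges go to bad left vertices. Let $\beta$ be the density of the bad right vertices. After the second pass only their edges can be wrong, so $\dist(R(y),f)\le\beta$. By Fact~\ref{fact:mixing},
\[
\beta/40\le\alpha\beta+10^{-3}\sqrt{\alpha\beta}\le\beta/80+10^{-3}\sqrt{\alpha\beta}.
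\]
Thus $\beta\le0.0064\,\alpha\le0.256\,\epsilon$. This proves the first item, with $\kappa_0=\Delta^2$ and $\rho_0=1/3200$.

\paragraph{The embedding.} Suppose first that $V$ is irreducible. For linear functionals $\ell_b:V\to\F$, one for each $b\in B$, define
\[
E(v)(g,b)=\ell_b(g^{-1}v).
\]
The third item holds for every choice of the functionals, since $E(hv)(g,b)=\ell_b((h^{-1}g)^{-1}v)$.

The values of $E(v)$ at the left vertex $(g,i)$ are $\ell_b(g^{-1}v)$, for $b$ starting at $i$. Its values at the right vertex $(g,i)$ are $\ell_b(s_bg^{-1}v)$, for $b$ ending at $i$. So $E(V)\subseteq\cT$ provided that, for every $i\in[d]$ and every $\pi$ in a basis of $C_0^\perp$,
\begin{equation}\label{eq:system}
\sum_{b\text{ starts at }i}\pi_b\,\ell_b=0
\qquad\text{and}\qquad
\sum_{b\text{ ends at }i}\pi_b\,(\ell_b\circ s_b)=0 .
\end{equation}
In each sum, the coordinates of $\pi$ are matched to the walks $b$ by our fixed order. This is a homogeneous linear system with $d\Delta\dim V$ unknowns and at most $2d\,(\Delta/3)\dim V$ scalar equations. It therefore has a nonzero solution, which Gaussian elimination finds.

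For this solution $E\ne0$, because $E(v)(1,b)=\ell_b(v)$. By the third item, $\ker E$ is a subrepresentation of $V$. It is not all of $V$, so it is zero.

In general, construct such a map on each irreducible summand, and let $E$ be their sum. The kernel of $E$ is again a subrepresentation. As the summands are pairwise non-isomorphic, the kernel is a sum of some of them. It contains none of them, so $E$ is injective.
\end{proof}

\section{Linear Maps and Products on Encoded Strings}\label{sec:ops}

In this section we implement the two operations from which a layer of a circuit is built. Each takes $O(\log S)$ moves.

\paragraph{Setup.} Let $S=2^r$, and apply Definition~\ref{def:psi} with $r$ blocks of two variables. Strings in $\F^S$ are then elements of $V=(\F^2)^{\otimes r}$. Let $X_i$ be the substitution that swaps $Y_{i,0}$ and $Y_{i,1}$, and let $Z_i$ be the one that negates $Y_{i,1}$. They act on the $i$th tensor factor by
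\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Since $X^2=Z^2=I$ and $XZ=-ZX$, they generate a group $G$ of order $2S^2$.

The matrices $I,X,Z,XZ$ span all $2\times2$ matrices over $\F$, because $\frac12(I\pm Z)$ and $\frac12X(I\pm Z)$ are the four matrix units. Taking tensor products, we see that $G$ spans all linear maps on $V$. In particular $V$ is irreducible. Take $\Omega$, $\cT$ and $E$ from Theorem~\ref{thm:symmetric}, and note that $|\Omega|=O(S^2\log S)$.

\paragraph{Expected Arrays.} We work with three-dimensional arrays in $\F^{\Omega\times\Omega\times\Omega}$. An array is \emph{valid} if it lies in $\cT\otimes\cT\otimes\cT$, which is a correctable code by Lemma~\ref{lem:closure}. A string $x\in\F^S$ is stored as the valid array
\[
[x]=E(x)\otimes\one\otimes\one .
\]
Permuting the three axes is a $1$-local map. So is multiplying entrywise by a fixed array. We need two more moves.

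\begin{lemma}[Acting on one digit]\label{lem:digit}
Let $\theta$ be a linear map on $\F^2\otimes\F^2$. Let $\theta_i$ be the map on $V\otimes V$ that applies $\theta$ to the $i$th factors of the two copies of $V$. There is a linear $16$-local map on arrays that sends
\[
(E\otimes E)(\xi)\otimes f\quad\text{to}\quad(E\otimes E)(\theta_i\xi)\otimes f
\]
for all $\xi\in V\otimes V$ and $f\in\F^\Omega$.
\end{lemma}

\begin{proof}
Write $\theta_i=\sum_{g,h}\mu_{g,h}\,g\otimes h$, where $g$ and $h$ range over $\{I,X_i,Z_i,X_iZ_i\}$. For each pair $(g,h)$, permute the array by $g$ along the first axis and by $h$ along the second. Then add the $16$ results with coefficients $\mu_{g,h}$. The claim follows from the third item of Theorem~\ref{thm:symmetric}.
\end{proof}

\begin{lemma}[Releasing an axis]\label{lem:release}
There is a local map that sends $A\otimes E(e_{\bz})$ to $A\otimes\one$, for every $A\in\F^{\Omega\times\Omega}$. The same holds for each of the other two axes.
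\end{lemma}

\begin{proof}
The word $f=E(e_{\bz})$ is a nonzero codeword of $\cT$, so its support has density more than $\rho_0$. Fix a map $\psi$ from $\Omega$ to this support that is at most $\lceil1/\rho_0\rceil$-to-one. At position $(\omega_1,\omega_2,\omega_3)$, output $y(\omega_1,\omega_2,\psi(\omega_3))/f(\psi(\omega_3))$.
\end{proof}

We use Lemma~\ref{lem:digit} for the two maps defined, for $a,b\in\{0,1\}$, by
\[
\mathsf{sum}(e_a\otimes e_b)=\delta_{ab}\,e_0\otimes e_0,\qquad
\mathsf{diag}(e_a\otimes e_b)=\delta_{ab}\,e_a\otimes e_0 .
\]
Here $\delta$ is the Kronecker delta. For a matrix $L\in\F^{S\times S}$, let $\widehat L=\sum_{\ba,\bb}L_{\ba,\bb}\,e_{\bb}\otimes e_{\ba}\in V\otimes V$.

\begin{framed}
\noindent\textbf{Algorithm 1: $\mathsf{Linear}_L$.}\quad Input: the array $[x]$.
\begin{enumerate}
\item Multiply entrywise by the fixed array $\one\otimes(E\otimes E)(\widehat L)$.
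\item For $i=1,\dots,r$, apply $\mathsf{sum}_i$ to the first two axes.
\item Release the first axis, and then the second.
\item Exchange the first and third axes.
\end{enumerate}
\noindent\textbf{Algorithm 2: $\mathsf{Product}$.}\quad Input: the arrays $[x]$ and $[x']$.
\begin{enumerate}
\item Exchange the first two axes of $[x']$, and multiply the result entrywise by $[x]$.
\item For $i=1,\dots,r$, apply $\mathsf{diag}_i$ to the first two axes.
\item Release the second axis.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:ops}
$\mathsf{Linear}_L$ outputs $[Lx]$, and $\mathsf{Product}$ outputs $[x\odot x']$. Each consists of $r+O(1)$ local maps, and every intermediate array is valid.
\end{lemma}

\begin{proof}
Line~1 of $\mathsf{Linear}_L$ produces $(E\otimes E\otimes E)(x\otimes\widehat L)$. The composition $\mathsf{sum}_r\cdots\mathsf{sum}_1$ sends $e_{\bb'}\otimes e_{\bb}$ to $\delta_{\bb'\bb}\,e_{\bz}\otimes e_{\bz}$. By Lemma~\ref{lem:digit} and linearity, Line~2 therefore produces the encoding of
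\[
\sum_{\ba,\bb,\bb'}x_{\bb'}L_{\ba,\bb}\,\delta_{\bb'\bb}\;e_{\bz}\otimes e_{\bz}\otimes e_{\ba}=e_{\bz}\otimes e_{\bz}\otimes Lx .
\]
By Lemma~\ref{lem:release}, Line~3 gives $\one\otimes\one\otimes E(Lx)$, and Line~4 gives $[Lx]$.

Line~1 of $\mathsf{Product}$ produces $E(x)\otimes E(x')\otimes\one$. The composition $\mathsf{diag}_r\cdots\mathsf{diag}_1$ sends $e_{\ba}\otimes e_{\bb}$ to $\delta_{\ba\bb}\,e_{\ba}\otimes e_{\bz}$. So Line~2 produces $E(x\odot x')\otimes E(e_{\bz})\otimes\one$, and Line~3 gives $[x\odot x']$.

Every intermediate array is a sum of tensor products of three words, each of which is $\one$ or lies in $E(V)$. All such words are in $\cT$, so the array is valid.
\end{proof}

\section{The Fault-Tolerant Circuit}\label{sec:circuit}

We keep the notation of Section~\ref{sec:ops}, and regard bits as the elements $0,1$ of $\F$.

\paragraph{Expected States.} The state is a triple $(A_0,A_1,A_2)$ of valid arrays. Between two layers of the simulated circuit it equals $([x],0,0)$, where $x$ is the current content of the wires.

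Every Boolean function of two bits agrees with a multilinear polynomial over $\F$. So a layer of the simulated circuit can be written as
\begin{equation}\label{eq:layer}
x\;\mapsto\;q+L_0x+(L_1x)\odot(L_2x)
\end{equation}
for a vector $q\in\F^S$ and matrices $L_0,L_1,L_2\in\F^{S\times S}$.

\begin{framed}
\noindent\textbf{Algorithm 3: One layer.}\quad Input: the state $([x],0,0)$.
\begin{enumerate}
\item Copy $A_0$ into $A_1$ and $A_2$.
\item In parallel for $j=0,1,2$, run $\mathsf{Linear}_{L_j}$ on $A_j$.
\item Run $\mathsf{Product}$ on $A_1$ and $A_2$, keeping the intermediate arrays in $A_1$.
\item Replace the state by $([q]+A_0+A_1,\,0,\,0)$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
By adding wires fixed to zero, we may assume that $S=2^r$.

\paragraph{Choice of Parameters.} Let $\cC$ be the direct sum of three copies of $\cT\otimes\cT\otimes\cT$. Its length is $n=3|\Omega|^3=O(S^6\log^3S)$. By Theorem~\ref{thm:symmetric} and Lemma~\ref{lem:closure}, it is $(\kappa,\rho)$-correctable for absolute constants $\kappa,\rho$. Increase $\kappa$ so that every move in Algorithm~3 is $\kappa$-local. The resulting $\kappa$ depends on neither $S$ nor the layer. Take $K,\gamma,\eta$ from Lemma~\ref{lem:compile}, put $W=Kn$, and define
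\[
\Enc(x)=\big\langle([x],0,0)\big\rangle .
\]
The map $x\mapsto[x]$ is linear and injective. By the first item of Lemma~\ref{lem:compile} and Gaussian elimination, $\Enc$ is an $\eta$-encoding. It depends only on $S$.

\paragraph{Correctness.} By Lemma~\ref{lem:ops}, Algorithm~3 sends $([x],0,0)$ to $([x'],0,0)$, where $x'$ is the right side of~\eqref{eq:layer}. It uses $2r+O(1)$ moves, and the state is in $\cC$ after each of them. Running it for each of the $D$ layers gives a sequence of $O(D\log S)$ moves that does not depend on $x$. These moves lead from $([x],0,0)$ to $([C(x)],0,0)$ through codewords of $\cC$. The second item of Lemma~\ref{lem:compile} turns them into a physical circuit of width $W$ and depth $O(D\log S)$ that $(\gamma,\eta)$-simulates $C$.

\paragraph{Running time.} The map $E$, the fixed arrays and the moves are all computed by linear algebra in dimension $\poly(S)$.
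\end{proof}

\section{The Fault-Tolerant Random-Access Machine}\label{sec:ram}

For sequential computation we need neither the substitutions $X_i$ nor tensor codes, and the width drops to $O(S\log S)$. The new difficulty is that addresses depend on the data. Each digit of the address must be available to the whole circuit at the moment it is used. The set-multilinear table provides this.

\paragraph{Setup.} Keep $V$ and $Z_i$ as in Section~\ref{sec:ops}, but now let $G$ be the group generated by $Z_1,\dots,Z_r$. It has order $S$. Since $Z_ie_{\ba}=(-1)^{a_i}e_{\ba}$, the space $V$ is a direct sum of pairwise non-isomorphic one-dimensional representations. Take $\Omega$, $\cT$ and $E$ from Theorem~\ref{thm:symmetric} for this group. Then $|\Omega|=O(S\log S)$.

For the registers, let $c=\lceil2p\rceil$ and $m=\lceil w^{1/c}\rceil\le\lceil\sqrt r\,\rceil$, and pad $z$ with zeros to length $m^c$. The domain $U=(\F^m)^c$ has size $3^{cm}=2^{O(\sqrt{\log S})}$. With $M=\lceil|\Omega|/|U|^2\rceil$, the length of $\Tab(z)$ is within a constant factor of $|\Omega|$. All constants in this section may depend on $p$.

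\paragraph{Expected States.} The state is $(A,B_1,B_2,Q)$, where $A,B_1,B_2\in\cT$ and $Q$ is a table. Between instructions it equals
\[
\big(E(x),\,0,\,0,\,\Tab(z)\big).
\]
By Lemmas~\ref{lem:closure} and~\ref{lem:table}, these states lie in a correctable code $\cC$ of length $O(S\log S)$. Let $\rho$ be its radius.

Fix $O(1)$-to-one maps in both directions between $\Omega$ and the positions of the table. By the first item of Lemma~\ref{lem:table}, a move may then use any constant number of register bits at every position and remain local. Each position obtains them from its own few entries of $Q$. Likewise, if $B_1$ is a constant array, every position may use its value. Write $e_i$ for the basis vector of register $i$.

Finally, use Fact~\ref{fact:expanders} to fix a $\lambda$-expander on $\Omega$ with $\lambda^2\le\rho\rho_0/2$. Let $\mathsf{OR}$ be the local map that outputs $1$ at a position if some neighbor holds a nonzero symbol, and $0$ otherwise.

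\begin{framed}
\noindent\textbf{Algorithm 4: One instruction.}

\smallskip
\noindent\emph{Gate} $z_i\gets\phi(z_j,z_k)$: add $(\phi(z_j,z_k)-z_i)\,\Tab(e_i)$ to $Q$.

\smallskip
\noindent\emph{Load or store} with register $i$:
\begin{enumerate}
\item Set $B_1\gets A$, and set $B_2$ to the fixed word $E\big(\sum_{\bb}e_{\bb}\big)$.
\item For $j=1,\dots,r$, read the address bit $a_j=z_j$, and replace each $B\in\{B_1,B_2\}$ by $\frac12\big(B+(-1)^{a_j}Z_j\cdot B\big)$.
\item Set $B_1\gets\mathsf{OR}(B_1)$.
\item For a load, add $(B_1-z_i)\,\Tab(e_i)$ to $Q$. For a store, add $(z_i-B_1)\,B_2$ to $A$, entrywise. In the same move, reset $B_1$ and $B_2$ to zero.
\end{enumerate}
\end{framed}

Here $\phi$ and $(-1)^{a_j}$ are extended arbitrarily from bits to all of $\F$.

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Every move above is local and is determined by the program alone. A gate takes one move, and a load or store takes $r+3$ moves. We exhibit the codewords required by Lemma~\ref{lem:compile}.

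\paragraph{Gates.} Since $\Tab$ is linear, the move produces exactly the table of the updated registers.

\paragraph{Loads and stores.} The operator $\frac12(I+(-1)^{a_j}Z_j)$ fixes $e_{\bb}$ if $b_j=a_j$, and sends it to zero otherwise. By the third item of Theorem~\ref{thm:symmetric}, both scratch arrays stay in $E(V)\subseteq\cT$ throughout Line~2. At its end,
\[
B_1=x_{\ba}E(e_{\ba}),\qquad B_2=E(e_{\ba}).
\]

For Line~3, we take the next codeword to be the state in which $B_1$ is $x_{\ba}\one\in\cT$. If $x_{\ba}=0$, the move produces this state exactly. If $x_{\ba}=1$, then $B_1$ is a nonzero codeword, so its support has density $\alpha>\rho_0$. Let $\beta$ be the density of the positions with no neighbor in this support. Fact~\ref{fact:mixing} gives $\alpha\beta\le\lambda\sqrt{\alpha\beta}$, and so $\beta\le\lambda^2/\rho_0\le\rho/2$. Hence the move lands within distance $\rho/2$ of the chosen codeword, as Lemma~\ref{lem:compile} allows.

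On that codeword, Line~4 of a load adds $(x_{\ba}-z_i)\Tab(e_i)$ to $\Tab(z)$. Line~4 of a store adds $(z_i-x_{\ba})E(e_{\ba})$ to $E(x)$. In both cases the result is exactly the expected state after the instruction.

\paragraph{Conclusion.} Choose $\kappa$ to bound the locality of all the moves and of the corrector for $\cC$. The radius $\rho$ was fixed before $\mathsf{OR}$ was chosen, so $\kappa$ is a constant. Apply Lemma~\ref{lem:compile} with
\[
\Enc(x,z)=\big\langle(E(x),0,0,\Tab(z))\big\rangle .
\]
This is an $\eta$-encoding because $E$ and $\Tab$ are linear and injective. The resulting circuit has width $O(S\log S)$ and depth $O(T_1+T_2\log S)$, and all its parts are constructed in polynomial time.
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
\emph{Repetition.} Place a $\frac16$-expander from Fact~\ref{fact:expanders} on the positions, and replace each symbol by a most frequent symbol among its neighbors. Suppose the errors have density $\alpha\le1/4$ before this step and $\beta$ after it. A position ends up wrong only if at least half of its edges lead to errors. Fact~\ref{fact:mixing} gives $\beta/2\le\alpha\beta+\frac16\sqrt{\alpha\beta}$. Hence $\beta\le\frac49\alpha$.

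\emph{Tensor products.} Let both codes be $(\kappa,\rho)$-correctable, with $\rho\le1$, and choose $j$ with $2^j\ge8/\rho$. Apply the row corrector $j$ times to every row, and then the column corrector $j$ times to every column. This map is $\kappa^{2j}$-local.

Suppose the error density is $\epsilon\le\rho^2/2$. Call a row \emph{heavy} if its error density exceeds $\rho$. The heavy rows form a fraction at most $\epsilon/\rho\le\rho/2$ of all rows. After the first pass, the errors outside heavy rows have total density at most $2^{-j}\epsilon$. These errors exceed density $\rho/2$ in at most a $2^{1-j}\epsilon/\rho$ fraction of the columns. Every other column has error density at most $\rho$, which the second pass shrinks by a factor $2^j$. The final error density is at most
\[
2^{1-j}\epsilon/\rho+2^{-j}\big(\epsilon/\rho+2^{-j}\epsilon\big)\le2^{2-j}\epsilon/\rho\le\epsilon/2 .
\]

\emph{Direct sums.} Correct each summand separately. Suppose every summand has radius at least $\rho$ and occupies at least a $\mu$ fraction of the positions. Then a total error density of at most $\mu\rho$ leaves every summand within its radius.
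\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compile}]
Let $\alpha=\rho/(4\kappa)$, and choose $j$ with $2^{-j}\rho\le\alpha/4$. Each map $R^j\circ\Lambda_t$ is $\kappa^{j+1}$-local.

Any such map is computed by a physical circuit of width $Kn$ and depth $K$, for a constant $K=K(\kappa,\rho)$. The circuit ignores the padding, and reads the unused two-bit pattern as the symbol $0$. It copies each input bit the required number of times with a binary tree. It then computes each output symbol from private copies with a circuit of constant size, and sets the remaining wires to zero. Our circuit is the concatenation of these $T$ \emph{stages}. Put
\[
\eta=\frac{\alpha}{K},\qquad\gamma=\frac{\alpha}{K\,2^{K+1}},
\]
so that $\eta W=\alpha n$.

A string within $\alpha n$ bits of $\langle f\rangle$ represents a word within relative distance $\alpha\le\rho$ of $f$. Applying $R$ to this word $\lceil\log_2n\rceil+1$ times recovers $f$. This proves the first item.

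For the second item, suppose that stage $t$ starts within $\alpha n$ bits of $\langle f_{t-1}\rangle$. First run the stage without faults. After $\Lambda_t$, the distance from $f_t$ is at most $\kappa\alpha+\rho/2\le\rho$. After $R^j$, it is at most $\alpha/4$. So the fault-free output is within $\alpha n/2$ bits of $\langle f_t\rangle$.

Now let $d_i$ be the number of bits in which the faulty and fault-free runs differ after $i$ layers of the stage. We have $d_0=0$, and fan-out two gives $d_i\le2d_{i-1}+\gamma W$. Thus $d_K\le2^K\gamma W=\alpha n/2$. The faulty stage therefore ends within $\alpha n$ bits of $\langle f_t\rangle$, and the claim follows by induction on $t$.
\end{proof}

\end{document}
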